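\documentclass[oneside]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}

\begin{document}

\begin{center}{\bfseries Measure equivalence rigidity of higher dimensional Thompson groups}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\tableofcontents

\section{Introduction}

Brin \cite{B1} introduced the groups $nV$, which act on the $n$-th power of the Cantor set and of which the first is Thompson's group $V$. He found a finite presentation of $2V$ in \cite{B2}. Every $nV$ is now known to be simple \cite{B3}, finitely presented \cite{HM} and of type $F_\infty$ \cite{FMWZ}. The group also determines its dimension. Bleak and Lanoue \cite{BL} used Rubin's reconstruction theorem to show that the $nV$ are pairwise non-isomorphic, and Matte Bon \cite{MB} showed that $mV$ embeds in $nV$ only if $m\le n$.

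We show that, for $n\ge2$, the group $nV$ can be recognized from much less than its multiplication. A \emph{coupling} of two countable groups is a nonzero standard measure space on which they have commuting, measure preserving actions, each with a fundamental domain of finite measure. Following Gromov, groups that have a coupling are called \emph{measure equivalent}. Two lattices in one locally compact group are measure equivalent. So are two groups that act freely on a probability space, preserving the measure and with the same orbits.

Our main result is that \emph{$nV$ is superrigid for measure equivalence for every $n\ge2$}. That is, a countable group that is measure equivalent to $nV$ contains $nV$ with finite index, once a finite normal subgroup is factored out (Theorem \ref{ME}). In particular $mV$ and $nV$ are measure equivalent only if $m=n$. For actions even the finite ambiguity disappears. If any free, ergodic, probability measure preserving action of $nV$ is orbit equivalent to a free action of any countable group, then the groups are isomorphic and the actions are conjugate (Theorem \ref{OE}). Also, a second countable, locally compact group that contains $nV$ as a lattice has a compact, open, normal subgroup (Theorem \ref{Lat}).

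All of this comes from a measurable form of Rubin's theorem. Every coupling of $mV$ with $nV$, for $m,n\ge2$, maps equivariantly to the set of homeomorphisms that conjugate one group to the other (Theorem \ref{Coup}). No integrability is assumed. This statement is false for $V$. The difference lies in the relation of \cite{B2} that interchanges vertical and horizontal cuts.

Measure equivalence rigidity began with Furman's work on higher rank lattices \cite{Fu}. Superrigidity was proved by Kida \cite{Ki} for non-exceptional mapping class groups. Later examples include $\mathrm{Out}(F_N)$ for $N\ge3$, due to Guirardel and Horbez \cite{GH}, and the Higman groups on at least five generators, due to Horbez and Huang \cite{HH}. Those three proofs use actions on hyperbolic spaces. We use instead a random walk version of a dimension argument (Section \ref{CocSec}) and an inequality for information (Section \ref{IntSec}). The first of these is a measurable counterpart to the use of asymptotic dimension in \cite{MB}. The passage from Theorem \ref{Coup} to the other theorems is by the method of \cite{Fu}; see also \cite{BFS,Ki}.

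We need Kazhdan's property (T) for $nV$. Sauer and Schesler \cite{SS} prove this for all sufficiently large $n$. In order to reach every $n\ge2$ we give a proof in Section \ref{TSec}. It uses their limiting argument, which they adapt from work of Nitsche on $\mathrm{Aut}(F_n)$.

\section{The group $nV$}

\subsection{Boxes and charts}

Let $C=\{0,1\}^{\mathbf N}$ and $K=C^n$. A tuple $w=(w_1,\dots,w_n)$ of finite binary words gives a \emph{prefix map}
\[p_w(z_1,\dots,z_n)=(w_1z_1,\dots,w_nz_n).\]
Its image is the \emph{box} $B_w$, and its \emph{depth} is the greatest of the lengths $|w_j|$. A map is \emph{piecewise prefix} if each point of its domain lies in a box $B_w$ on which the map equals some $p_vp_w^{-1}$. A \emph{chart} is an injective, piecewise prefix map from $K$ to $K$. The charts form a countable monoid, and $G=nV$ is its group of units. We use that $G$ is infinite, finitely generated and simple. Thus it is perfect and has no proper subgroup of finite index.

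Call a clopen set \emph{proper} if it is neither empty nor all of $K$. Two proper sets are \emph{separated} if they are disjoint and their union is proper. We apply these words to charts by way of their images.

Every nonempty clopen set $U$ is the image of a chart, since $K$ can be cut into any number of boxes. Hence the subgroup $G_U$ of elements that are the identity off $U$ is isomorphic to $G$. Hence also every piecewise prefix bijection between proper sets extends to an element of $G$. So $G$ is transitive on proper charts and on ordered pairs of separated charts. The stabilizer of a chart $a$ is $G_{K\setminus a(K)}$. By simplicity, the groups $G_U$ with $U$ proper generate $G$.

Let $V_j\le G$ be the copy of $V$ that acts on the $j$-th coordinate, and let $Q=V_1\times\dots\times V_n$. If the prefix map $p$ adds a digit to some coordinate other than the $j$-th, then
\begin{equation}\label{Inter}
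\gamma p=p\gamma\qquad(\gamma\in V_j).
\end{equation}
This is the form in which we use relation (6) of \cite{B2}.

\subsection{Conventions}

Measure spaces are standard, actions on them preserve the measure, and null sets are ignored. Spaces of closed sets have the Hausdorff topology and spaces of homeomorphisms have the uniform topology. The families of closed sets built below use only countable intersections, products and projections of compact sets, so they are measurable.

\subsection{Random closed sets}

The next two lemmas hold for all $n\ge1$.

\begin{lemma}\label{Closed}
A random closed subset $F$ of $K\times K$ whose law is invariant under the diagonal action of $G$ is almost surely empty, the diagonal, or $K\times K$.
\end{lemma}

\begin{proof}
For a separated pair $(A,B)$ consider the event that $F$ meets $A\times B$. These events all have the same probability. So shrinking $A$ and $B$ changes the event only by a null set. Any two separated pairs can be shrunk until both lie in a single separated pair. Thus all the events agree almost surely. The sets $A\times B$ form a basis for the complement of the diagonal, so $F$ is everything or lies in the diagonal. The same argument, with proper sets in place of separated pairs, shows that $F$ misses or contains the diagonal.
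\end{proof}

\begin{lemma}\label{Conj}
A random homeomorphism $\theta$ of $K$ whose law is invariant under conjugation by $Q$ is almost surely the identity.
\end{lemma}

\begin{proof}
Fix $j$. For each clopen set $A\subseteq K$ defined by the coordinates other than the $j$-th, put
\[F_A=\{(z_j,\theta(z)_j)\mid z\in A\}\subseteq C\times C.\]
The law of $F_A$ is $V$-invariant, so almost surely every $F_A$ is as in Lemma \ref{Closed}. Given $z$, choose $A\ni z$ so small that the first digit of $\theta(z')_j$ is the same for all $z'\in A$ with $z'_j=z_j$. Then $F_A$ is neither empty nor $C\times C$, and so $\theta(z)_j=z_j$.
\end{proof}

\subsection{Depth and height}

For $h\in nV$, let $\|h\|$ be the least $r$ such that each point lies in a box $B_w$ on which $h=p_vp_w^{-1}$, with $p_v$ and $p_w$ of depth at most $r$. Clearly $\|h^{-1}\|=\|h\|$. Composing prefix replacements one coordinate at a time gives $\|h'h\|\le\|h'\|+\|h\|$.

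If $h=p_vp_w^{-1}$ near $y$, then the \emph{height} of $h$ at $y$ is the vector $\beta(h,y)\in\mathbf Z^n$ with entries $\beta_j(h,y)=|v_j|-|w_j|$. This does not depend on the choice of $v$ and $w$, and it makes sense for any piecewise prefix map. We have
\[\beta(h'h,y)=\beta(h',hy)+\beta(h,y),\qquad|\beta_j(h,y)|\le\|h\|.\]

A long product does not read far into a point as long as its height stays bounded.

\begin{lemma}\label{Stack}
Suppose that $\|h_i\|\le u$ and $|\beta_j(h_i\cdots h_1,y)|\le u$ for all $i\le q$ and all $j$. Then $h_q\cdots h_1p_w=p_v$ for prefix maps $p_w,p_v$ of depth at most $3u$ with $y\in B_w$.
\end{lemma}

\begin{proof}
Take $B_w\ni y$ with all $|w_j|=2u$. Suppose that $h_i\cdots h_1p_w$ is a prefix map. Its words have lengths $2u+\beta_j(h_i\cdots h_1,y)$, which lie between $u$ and $3u$. So its image lies in a box on which $h_{i+1}$ is a single prefix replacement, and the induction continues.
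\end{proof}

\section{Property (T)}\label{TSec}

\subsection{Cells}

In this section $n\ge2$. Let $K_1,K_2,\dots$ be disjoint copies of $K$, called \emph{cells}. Piecewise prefix maps may now carry pieces from one cell to another. For a finite nonempty set $I$ of indices, let $G(I)$ be the group of piecewise prefix homeomorphisms that are the identity off the cells indexed by $I$. It is isomorphic to $G$. Put $G_q=G(\{1,\dots,q\})$ and $G_\infty=\bigcup G_q$. For $n=2$ this is a subgroup of the group $\widehat{2V}$ of \cite{B2}.

If $e$ is a piecewise prefix bijection between disjoint compact open sets, let $\tau_e$ be the involution that exchanges them by $e$ and $e^{-1}$. By simplicity, the involutions of this kind in $G(I)$ generate it. Cutting $e$ into pieces shows that, when $|I|\ge2$, the group $G(I)$ is generated by the $G(\{i,j\})$ with $i,j\in I$ distinct.

\subsection{Pythagorean lengths}

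Call a function $|\cdot|\colon G_\infty\to[0,\infty)$ a \emph{Pythagorean length} if it is subadditive, is unchanged by inversion and by conjugation by permutations of the cells, and satisfies
\[|gh|^2=|g|^2+|h|^2\qquad\text{for }g\in G(I),\ h\in G(J),\ I\cap J=\emptyset.\]

\begin{lemma}\label{Pyth}
For a Pythagorean length put $M(q)=\sup\{|g|\mid g\in G_q\}$. Then $M(q)=O(\sqrt q)$ as $q$ runs over the powers of $2$.
\end{lemma}

\begin{proof}
For $g\in G_r$ let $g'$ be its copy on the cells $r+1,\dots,2r$. If $agg'a^{-1}=g$, then $\sqrt2\,|g|\le|g|+2|a|$, and so
\begin{equation}\label{Absorb}
|g|\le5|a|.
\end{equation}

Let $W_j\le G_5$ consist of the elements that read and change only the cell and the $j$-th coordinate. Halve each of $K_1,\dots,K_5$ in some other coordinate. Choose $a\in G_{11}$ that carries $K_i$ and $K_{i+5}$ to the two halves of $K_i$ by prefix maps. By \eqref{Inter} we have $agg'a^{-1}=g$ for all $g\in W_j$. So the length is bounded on $W_j$.

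Next let $e$ be a piecewise prefix bijection from a clopen subset of $K_1$ to one of $K_2$, and suppose that $\beta_j(e,\cdot)$ has a constant value $d$ for some $j$. Choose $k$ so that the domain of $e$ is a union of boxes, with all words of length $k$, on each of which $e$ is a prefix replacement. Define $a\in W_j$ as follows.
\begin{itemize}
\item It maps $K_1\cup K_3$ onto $K_1$ by inserting a digit after place $k$ of the $j$-th coordinate, namely $0$ on $K_1$ and $1$ on $K_3$.
\item It maps $K_2\cup K_4$ onto $K_2$ in the same way, inserting after place $k+d$.
\item It maps $K_5$ onto $K_3\cup K_4\cup K_5$.
\end{itemize}
Then $a\tau_e\tau_e'a^{-1}=\tau_e$. By \eqref{Absorb}, the length is bounded on all such $\tau_e$.

Now let $g\in G$. For large $k$ we have $gp_w=p_{v(w)}$ for every $w$ with all words of length $k$. Let $v'(w)$ be $v(w)$ with its first word replaced by the concatenation $w_1\cdots w_n$. Define $e$ by $ep_w=p_{v'(w)}$. Then $e$ is a chart with $\beta_1$ constant, and $f=ge^{-1}$ has $\beta_2=0$. Regard $e$ as going from $K_1$ to $K_2$, and $f$ as going from $K_2$ to $K_3$. The element $\tau_f\tau_e\tau_f$, followed by the exchange of $K_1$ and $K_3$, is $g$ on $K_1$ and $g^{-1}$ on $K_3$. Its length is $\sqrt2\,|g|$. Hence $M(1)$ is finite.

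Finally, fix $a\in G_3$ that maps $K_1\cup K_2$ onto $K_1$. The product of copies of $a$ on $q$ disjoint triples of cells has length $\sqrt q\,|a|$. It conjugates the group on $2q$ of the cells to the group on $q$ of them. So $M(2q)\le M(q)+2\sqrt q\,|a|$, and the lemma follows.
\end{proof}

\subsection{A limit of harmonic cocycles}

Shalom \cite[Theorem 6.1]{Sh} shows that a finitely generated group without property (T) has an orthogonal representation with a cocycle $b$ that is not a limit of coboundaries. Let $S$ be a finite symmetric list of generators. View cocycles as vectors $(b(s))_{s\in S}$, and project $b$ orthogonally away from the coboundaries. The result is a nonzero cocycle with $\sum_{s\in S}b(s)=0$.

The count in the next proof is that of \cite[Section 3]{SS}, applied to cells instead of coordinates.

\begin{prop}\label{T}
For $n\ge2$ the group $nV$ has property {\rm(T)}.
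\end{prop}

\begin{proof}
Suppose not. Fix a finite symmetric generating set of $G_2$ that is invariant under exchange of the cells, and let $S_{ij}$ be its copy in $G(\{i,j\})$. For a cocycle $b$ write $|g|=\|b(g)\|$ and $d_{ij}=\sum_{s\in S_{ij}}b(s)$.

For each $q\ge4$ there is a nonzero cocycle on $G_q$ with $\sum_{i<j\le q}d_{ij}=0$. Take the direct sum of its conjugates by the permutations of the cells, and rescale so that $\sum_{s\in S_{12}}|s|^2=1$. Now lengths and inner products are invariant under these permutations, so
\begin{equation}\label{Count}
0=\|d_{12}\|^2+2(q-2)\langle d_{12},d_{13}\rangle+\tbinom{q-2}2\langle d_{12},d_{34}\rangle.
\end{equation}
We have $b(s)+b(s^{-1})=(1-s^{-1})b(s)$, and $(1-t)b(s)=(1-s)b(t)$ when $s$ and $t$ commute. Therefore
\begin{equation}\label{Opp}
4\langle d_{12},d_{34}\rangle=\sum_{s\in S_{12},\,t\in S_{34}}\|(1-t)b(s)\|^2\ge0.
\end{equation}

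Let $q\to\infty$ along a sequence on which $|g|$ converges for each $g\in G_\infty$. The square of the limit is conditionally of negative type, so it comes from a cocycle on $G_\infty$ \cite[Section 2.10]{BHV}. From now on $b$ is this cocycle. By \eqref{Count} and \eqref{Opp} it satisfies
\begin{equation}\label{Signs}
\langle d_{12},d_{34}\rangle=0,\qquad\langle d_{12},d_{13}\rangle\le0.
\end{equation}

Let $I$ and $J$ be disjoint, and enlarge them to have at least two elements each. By \eqref{Opp} and \eqref{Signs}, the set $b(G(I))$ lies in the space of $G(J)$-fixed vectors. The projection of $b|_{G(J)}$ to that space is a homomorphism, and is zero since $G(J)$ is perfect. So for $g\in G(I)$ and $h\in G(J)$, the vector $b(hg)=b(h)+b(g)$ is an orthogonal sum. Thus $|\cdot|$ is a Pythagorean length.

Let $q$ be a power of $2$. By Lemma \ref{Pyth} the set $b(G_q)$ is bounded. Its circumcenter $v$ satisfies $b(g)=v-gv$ on $G_q$, and $\|v\|=O(\sqrt q)$. Since $|s|^2=2\langle b(s),v\rangle$, we get from \eqref{Signs} that
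\[\binom q2=2\Big\langle\sum_{i<j\le q}d_{ij},v\Big\rangle\le2\binom q2^{1/2}\|d_{12}\|\,\|v\|=O(q^{3/2}).\]
This is false for large $q$.
\end{proof}

\section{Cocycles into $nV$}\label{CocSec}

\subsection{Tame charts}\label{TameSec}

From here on, $H=nV$ acts on $L=C^n$, and $I$ is the set of charts of $L$. Suppose that a countable group acts on a probability space $(X,\mu)$ with a measurable cocycle $c$ into $H$, so that $c(g'g,x)=c(g',gx)c(g,x)$. The group acts on $Y=X\times I$ by
\[g(x,e)=(gx,c(g,x)e),\]
and preserves the product of $\mu$ with counting measure.

Let $\Gamma$ be a subgroup with property (T). Let $P$ be the operator that averages over a finite symmetric generating set of $\Gamma$ containing $1$. There is a $\rho<1$ such that, in every unitary representation, $P$ is within $\rho$ in norm of the projection to the invariant vectors.

Call a measurable subset of $Y$ \emph{thin} if its fibers over $X$ are finite. Let $T_\Gamma$ be the essential union of the $\Gamma$-invariant thin sets. Its points are \emph{tame} for $\Gamma$. A $\Gamma$-invariant thin set is a countable union of $\Gamma$-invariant sets of finite measure, and a set of finite measure is thin. So $L^2(Y\setminus T_\Gamma)$ has no nonzero invariant vector, and $P$ has norm at most $\rho$ there.

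It also follows that $T_\Gamma$ is the set where $\limsup_tP^t1_{X\times\{e\}}>0$ for some $e\in I$. Indeed these functions converge exponentially fast in $L^2$, hence almost everywhere. This description does not mention $\mu$, so tameness is unchanged on passing to ergodic components.

Define a closed subset of $L$ by
\[Z_\Gamma(x)=L\setminus\bigcup\{e(L)\mid(x,e)\in T_\Gamma\}.\]
It increases with $\Gamma$, and
\begin{equation}\label{ZEq}
Z_{g\Gamma g^{-1}}(gx)=c(g,x)Z_\Gamma(x).
\end{equation}

\begin{lemma}\label{Glue}
The point $(x,e)$ is tame for $\Gamma$ if and only if $e(L)$ misses $Z_\Gamma(x)$.
\end{lemma}

\begin{proof}
One direction is the definition. Suppose that $e(L)$ misses $Z_\Gamma(x)$. By compactness, $L$ is cut into finitely many boxes $B_w$ with $ep_w=e_wf_w$, where $f_w$ is a chart and $(x,e_w)$ is tame. The $(x,e_w)$ all lie in one term $\Omega$ of a fixed increasing sequence of invariant thin sets with union $T_\Gamma$. Consider the set of $(x',e')$ such that, for each $w$, we have $e'p_w=e''f_w$ for some $(x',e'')\in\Omega$. It is invariant and thin, and contains $(x,e)$. Only countably many sets arise in this way.
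\end{proof}

\subsection{Strategy}

The rest of this section proves the following.

\begin{prop}\label{Dim}
Let $k=2^n$, and let $\Gamma=\Gamma_1\times\dots\times\Gamma_k$ be a product of groups with property {\rm(T)}. For every action of $\Gamma$ on $(X,\mu)$ and every cocycle into $nV$, we have $Z_{\Gamma_1}(x)\cap\dots\cap Z_{\Gamma_k}(x)=\emptyset$ for almost every $x$.
\end{prop}

A random walk in each factor gives a $k$-dimensional grid in $\Gamma$. Height at a point $y$ maps the grid to $\mathbf Z^n$. For reasons of dimension, some path crosses the grid at almost constant height. By Lemma \ref{Stack} this path carries one prefix map of small depth to another. The spectral gap makes this very unlikely for charts that are not tame. The difficulty is that $c$ need not be integrable, so the walks must be steered away from the places where $c$ is large.

We may assume that $\Gamma$ is ergodic. Write $S_i$, $P_i$, $T_i$ and $Z_i$ for the generating set, operator, tame set and closed set of $\Gamma_i$, and use one $\rho$ for all $i$. Let $\Gamma^i$ be the product of the factors other than $\Gamma_i$, and let $\F_i$ be the $\sigma$-algebra of $\Gamma^i$-invariant sets. The projection of an $\F_i$-measurable function to the $\Gamma_i$-invariant functions is $\Gamma$-invariant, hence constant. So $P_i$ is within $\rho$ of a rank one projection on $L^2(\F_i)$. Since the sets in $\F_j$ are $\Gamma_i$-invariant for $j\ne i$, it also follows that the $\F_i$ are independent.

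\subsection{Linear growth}

\begin{lemma}\label{Lin}
Fix $i$ and $\varepsilon>0$. There are a set $A_i\in\F_i$ with $\mu(A_i)>1-\varepsilon$, an integer $D$, and bounded $\F_i$-measurable functions $\eta_r$ decreasing to $0$, with the following property. If $\gamma=s_R\cdots s_1$ with letters in $S_i$, and the points $x,s_1x,\dots,\gamma x$ all lie in $A_i$, then
\[\PP\big(\|c(\gamma,\cdot)\|>DR\mid\F_i\big)(x)\le\eta_R(x)+\eta_R(\gamma x).\]
\end{lemma}

\begin{proof}
The group $\Gamma^i$ has property (T). So there are a finite set $S\subseteq\Gamma^i$ and a constant $\kappa$ with $\|f-\EE(f\mid\F_i)\|_2^2\le\kappa\sum_{s\in S}\|f\circ s-f\|_2^2$ for all $f\in L^2(X)$. Applying this to $f1_A$ for $A\in\F_i$ gives
\begin{equation}\label{Poin}
\operatorname{Var}(f\mid\F_i)\le\kappa\sum_{s\in S}\EE(|f\circ s-f|^2\mid\F_i).
\end{equation}

Put $\chi(x)=\max_{s\in S}\|c(s,x)\|$. For $\gamma\in\Gamma_i$ put $f_\gamma(x)=\|c(\gamma,x)\|$, and let $M_\gamma$ be its least conditional median given $\F_i$. For $s\in S$ we have $c(\gamma,sx)c(s,x)=c(s,\gamma x)c(\gamma,x)$, and so
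\[|f_\gamma(sx)-f_\gamma(x)|\le\chi(x)+\chi(\gamma x).\]
Apply \eqref{Poin} to $f=\min\{1,(f_\gamma-M_\gamma)^+/r\}$. This function vanishes with conditional probability at least $1/2$, so its conditional variance is at least $\frac12\PP(f=1\mid\F_i)$. With $\eta_r=2\kappa|S|\,\EE(\min\{1,\chi/r\}\mid\F_i)$ we obtain
\begin{equation}\label{Tail}
\PP(f_\gamma\ge M_\gamma+r\mid\F_i)\le\eta_r+\eta_r\circ\gamma\qquad\text{for all }\gamma\in\Gamma_i.
\end{equation}

Let $A_i$ be the set where $\eta_d\le1/8$ and $M_s\le d$ for all $s\in S_i$, with $d$ so large that $\mu(A_i)>1-\varepsilon$. Suppose that $s\in S_i$ and $x,\gamma x,s\gamma x\in A_i$. We have $f_{s\gamma}\le f_s\circ\gamma+f_\gamma$. By \eqref{Tail}, each term on the right exceeds its median by $d$ or more with conditional probability at most $1/4$ at $x$. Hence
\[M_{s\gamma}(x)\le M_s(\gamma x)+M_\gamma(x)+2d\le M_\gamma(x)+3d.\]
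So $M_\gamma(x)\le3dR$ for $\gamma$ and $x$ as in the statement. Take $D=3d+1$ and use \eqref{Tail} with $r=R$.
\end{proof}

\subsection{Conditioned walks}

We keep the walks inside the sets $A_i$ by a Doob transform. Choose $\lambda<1$ with $\lambda^k>\rho$. Take the $A_i$ from Lemma \ref{Lin} with $2\mu(A_i)-1>\lambda$, and use one $D$ for all $i$.

The operator $1_{A_i}P_i1_{A_i}$ on $L^2(\F_i)$ is self-adjoint and preserves positivity. Testing it on the constant function shows that the top $\lambda_i$ of its spectrum exceeds $\lambda$. The operator is within $\rho$ of one of rank one, so $\lambda_i$ is an eigenvalue. Taking an absolute value gives a unit eigenvector $\psi_i\ge0$, supported in $A_i$. Put $\psi=\psi_1\cdots\psi_k$. By independence, $\nu=\psi^2\mu$ is a probability measure.

The \emph{$i$-th walk}, from a point $x$ with $\psi_i(x)>0$, chooses $s\in S_i$ with probability
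\[\frac{\psi_i(sx)}{\lambda_i|S_i|\,\psi_i(x)}\]
and moves to $sx$. It stays in $A_i$. The function $\psi_j$ is $\Gamma_i$-invariant for $j\ne i$. So the $i$-th walk is reversible both for $\nu$ and for $\psi_i^2\mu$, and its steps do not change the transition probabilities of the other walks.

\subsection{A random grid}

Fix integers $\ell$ and $R$. Choose $x$ with law $\nu$, and run the $k$ walks independently from $x$ for $\ell R$ steps each. For $t\in\{0,\dots,\ell\}^k$, let $\gamma_t\in\Gamma$ have as its $i$-th component the product of the first $t_iR$ steps of the $i$-th walk. Put
\[x_t=\gamma_tx,\qquad h_{t',t}=c(\gamma_{t'}\gamma_t^{-1},x_t).\]
By reversibility, the same random grid results from choosing $x_t$ with law $\nu$ and running independent walks from it, forward and backward in each direction. Thus $x_t$ has law $\nu$, and $\gamma_{t'}\gamma_t^{-1}$ comes from $|t'_j-t_j|R$ steps of the $j$-th walk from $x_t$, for each $j$.

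\begin{lemma}\label{Edges}
For fixed $\ell$, with probability tending to $1$ as $R\to\infty$, we have $\|h_{t',t}\|\le kDR$ whenever $\max_j|t_j-t_j'|\le1$.
\end{lemma}

\begin{proof}
The number of pairs is fixed. So it suffices to show that the probability that $\|c(\gamma,x)\|>DR$ tends to $0$, where $x$ has law $\nu$ and $\gamma$ comes from $R$ steps of the $i$-th walk. Suppose first that $x$ has law $\psi_i^2\mu$ instead. The density and the transition probabilities are then $\F_i$-measurable. By Lemma \ref{Lin} and stationarity, the probability is at most $2\int\eta_R\psi_i^2\,d\mu$, which tends to $0$. The measure $\nu$ has a density with respect to $\psi_i^2\mu$ that does not depend on $R$. Truncating this density shows that the probability tends to $0$ for $\nu$ as well.
\end{proof}

Let $I_r$ be the set of prefix maps of depth at most $r$. It has at most $2^{n(r+1)}$ elements.

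\begin{lemma}\label{Cross}
Suppose that $t_i=0$ and $t'_i=\ell$. The probability that some $e\in I_r$ has $(x_t,e)\notin T_i$ and $h_{t',t}e\in I_r$ is at most $2^{n(r+1)}(\rho/\lambda^k)^{\ell R}$.
\end{lemma}

\begin{proof}
Put $d_j=|t_j'-t_j|R$. Take words of lengths $d_j$ in the $S_j$, with product $\gamma$. The probability that the walks from a point $x'$ follow these words is at most
\[\lambda^{-k\ell R}\,\frac{\psi(\gamma x')}{\psi(x')}\prod_j|S_j|^{-d_j}.\]
Define $f\in L^2(Y)$ by $f(x',e)=\psi(x')1_{I_r}(e)$. Integrating against $\nu$, we see that the expected number of charts $e$ as in the statement is at most
\[\lambda^{-k\ell R}\big\langle f1_{Y\setminus T_i},\,P_1^{d_1}\cdots P_k^{d_k}f\big\rangle.\]
The $P_j$ are commuting self-adjoint contractions, $d_i=\ell R$, and $P_i$ has norm at most $\rho$ on $L^2(Y\setminus T_i)$. So the inner product is at most $\rho^{\ell R}\|f\|^2=\rho^{\ell R}|I_r|$.
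\end{proof}

\subsection{Crossing the grid}

We use the $k$-dimensional Hex theorem \cite{Ga}. If the points of $\{0,\dots,\ell\}^k$ are given colors $1,\dots,k$, then for some $i$ there is a path of color $i$ from the face $t_i=0$ to the face $t_i=\ell$. Consecutive points of the path differ by at most $1$ in each coordinate.

\begin{proof}[Proof of Proposition \ref{Dim}]
Choose $\ell$ with $2^{3nkD}(\rho/\lambda^k)^\ell<1$, and put $u=kDR$ and $r=3u$. For large $R$ there is positive probability that the conclusion of Lemma \ref{Edges} holds and that none of the events of Lemma \ref{Cross} occurs. Take such a grid, and suppose that $y$ lies in every $Z_i(x)$.

Cut $\mathbf Z^n$ into cubes of side $u$, and color the cube of a vector $\beta$ by the parities of the numbers $\lfloor\beta_j/u\rfloor$. This uses $k$ colors. Two vectors of one color that differ by at most $u$ in each entry lie in the same cube. Give $t$ the color of $\beta(h_{t,0},y)$. The Hex theorem gives a path of one color from some $t$ with $t_i=0$ to some $t'$ with $t'_i=\ell$. The height moves by at most $u$ at each step, so it stays in one cube along the path.

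By Lemma \ref{Stack}, there is an $e\in I_r$ with $h_{t',t}e\in I_r$ whose image contains $h_{t,0}y$. That point lies in $Z_i(x_t)$ by \eqref{ZEq}, so $(x_t,e)\notin T_i$. This is one of the excluded events.

Thus $\bigcap Z_i(x)$ is empty on a set of positive measure. That set is invariant by \eqref{ZEq}, and so has full measure.
\end{proof}

\section{Couplings}\label{CoupSec}

\subsection{The setting}

Let $G=mV$ act on $K=C^m$ and $H=nV$ on $L=C^n$, with $m,n\ge2$. Let $\Sigma$ be a coupling of $G$ and $H$. Let $X$ be a fundamental domain for $H$, with normalized measure $\mu$. For $g\in G$ and $x\in X$, define $c(g,x)\in H$ by requiring that $g\cdot x=c(g,x)gx$ lie in $X$. This gives an action of $G$ on $X$ and a cocycle.

The groups $G_U$ have property (T) by Proposition \ref{T}. Write $Z_U$ for $Z_{G_U}$, and extend it to $\Sigma$ by $Z_U(hx)=hZ_U(x)$. Define
\[R_\sigma=\{(z,y)\in K\times L\mid y\in Z_U(\sigma)\text{ for every clopen }U\ni z\}.\]
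This set is closed, and \eqref{ZEq} gives $R_{gh\sigma}=(g\times h)R_\sigma$.

\begin{lemma}\label{Rel}
Under $R_\sigma$, each $z\in K$ is related to some $y$, and each $y\in L$ is related to fewer than $2^n$ points $z$.
\end{lemma}

\begin{proof}
Suppose that $U$ is nonempty and that $Z_U(x)$ is empty on a set of positive measure. There $(x,1)$ is tame for $G_U$, by Lemma \ref{Glue}. So $X\times H$ contains a $G_U$-invariant set of finite positive measure. The map $(x,h)\mapsto h^{-1}x$ identifies $X\times H$ with $\Sigma$ as a $G$-space. But $G$ has a fundamental domain in $\Sigma$, so no infinite subgroup preserves such a set. Thus the $Z_U(\sigma)$ are nonempty. They decrease as $U$ shrinks to $z$, and compactness gives the first claim.

If $2^n$ distinct points were related to $y$, they would have disjoint clopen neighborhoods $U_i$ with $y$ in every $Z_{U_i}(\sigma)$. Proposition \ref{Dim} excludes this for each of the countably many choices of the $U_i$.
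\end{proof}

\subsection{A homeomorphism from a coupling}

Exchanging the roles of $G$ and $H$ gives a second equivariant closed relation $R'_\sigma\subseteq K\times L$. Under it, each $y$ is related to some $z$, and each $z$ to finitely many $y$.

\begin{lemma}\label{Graph}
The relations $R_\sigma$ and $R'_\sigma$ are equal, and are the graph of a homeomorphism $\varphi_\sigma\colon K\to L$.
\end{lemma}

\begin{proof}
Let $F_\sigma$ be the set of $(z,z')$ such that $(z,y)\in R'_\sigma$ and $(z',y)\in R_\sigma$ for some $y$. It is closed and nonempty, and each $z$ occurs with only finitely many $z'$. Since $F_{g\cdot x}=gF_x$, Lemma \ref{Closed} shows that $F_\sigma$ is the diagonal. In the same way, the set of $(y,y')$ such that $(z,y)\in R_\sigma$ and $(z,y')\in R'_\sigma$ for some $z$ is the diagonal of $L\times L$.

As these two sets contain the diagonals, $R_\sigma\cap R'_\sigma$ projects onto both $K$ and $L$. As they contain nothing else, a pair in $R_\sigma\cup R'_\sigma$ that shares an entry with a pair in $R_\sigma\cap R'_\sigma$ equals that pair. So $R_\sigma=R'_\sigma$ is the graph of a bijection. The graph is closed, so the bijection is a homeomorphism.
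\end{proof}

Equivariance now reads
\begin{equation}\label{PhiEq}
\varphi_{gh\sigma}=h\varphi_\sigma g^{-1},\qquad\varphi_{g\cdot x}=c(g,x)\varphi_xg^{-1}.
\end{equation}

\begin{lemma}\label{Supp}
For each proper set $U$ we have $Z_U(x)\subseteq\varphi_x(U)$.
\end{lemma}

\begin{proof}
The probability that $Z_U(x)$ meets $\varphi_x(W)$ is the same for all separated pairs $(U,W)$. Fix $W$ and shrink $U$ to a point $z\notin W$. The compact sets $Z_U(x)$ decrease to $\{\varphi_x(z)\}$, so the probability tends to $0$ and therefore is $0$. The complement of $U$ is a union of two sets separated from $U$.
\end{proof}

\section{The interchange relation}\label{IntSec}

\subsection{Strategy}

We keep the setting of Section \ref{CoupSec}, and will show that $\varphi_xG\varphi_x^{-1}\le H$. We use only the action on $X$, the second formula in \eqref{PhiEq}, and Lemma \ref{Supp}. These pass to ergodic components by Section \ref{TameSec}, so we assume that $G$ is ergodic on $X$.

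By \eqref{Inter}, an element of $V_j$ consists of two copies of itself side by side. So the value of the cocycle at that element determines two independent copies of itself, up to a bounded number of choices. This is possible only if the value carries a bounded amount of information.

\subsection{Independence}

\begin{lemma}\label{Ind}
Let $a$ and $a'$ be separated charts of $K$. A random variable on $X$ that is invariant under the stabilizer of $a$ is independent of one that is invariant under the stabilizer of $a'$.
\end{lemma}

\begin{proof}
It suffices to show that $\langle f,f'\rangle=0$ for real functions $f,f'\in L^2(X)$ of mean zero with these invariances. Define $f_e$ and $f'_e$ for all proper charts $e$ by $f_{ga}=gf$ and $f'_{ga'}=gf'$. On separated pairs $(e,e')$, the product $\langle f_e,f_{e'}\rangle$ has a constant value $\alpha$, and $\langle f_e,f'_{e'}\rangle=\langle f,f'\rangle$.

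Choose charts $e_l$ whose images are disjoint and converge to a point $z$ lying in none of them. Pass to a subsequence so that $f_{e_l}$ converges weakly to some $v$. If $g=1$ or $gz\ne z$, then
\[\langle v,gv\rangle=\lim_l\lim_{l'}\langle f_{e_l},f_{ge_{l'}}\rangle=\alpha.\]
So $gv=v$ whenever $gz\ne z$. Such elements generate $G$, and so $v=0$ by ergodicity. For a chart $e'$ whose image misses $z$, we get $\langle f,f'\rangle=\lim_l\langle f_{e_l},f'_{e'}\rangle=0$.
\end{proof}

\subsection{Local homeomorphisms}

\begin{lemma}\label{Omega}
There are measurable maps $x\mapsto\omega^a_x\in\Homeo(K,L)$, one for each proper chart $a$ of $K$, such that $\varphi_xa(\omega^a_x)^{-1}$ is a chart of $L$ and $\omega^{ga}_{g\cdot x}=\omega^a_x$ for all $g\in G$.
\end{lemma}

\begin{proof}
Fix $a$ with image $U$. By \eqref{PhiEq}, the set $\Omega=\{(x,e)\in Y\mid e(L)=\varphi_x(U)\}$ and the function $e^{-1}\varphi_xa$ on it are invariant under $G_{K\setminus U}$. By Lemmas \ref{Supp} and \ref{Glue}, the set $\Omega$ is the union of a sequence of thin sets invariant under this group. Given $x$, take the first of them with a nonempty fiber over $x$. Let $\omega^a_x$ be the least value of the function on that finite fiber, in a fixed Borel ordering of $\Homeo(K,L)$. Then $\omega^a$ is invariant under the stabilizer of $a$. So the formula $\omega^{ga}_{g\cdot x}=\omega^a_x$ defines the remaining maps, and \eqref{PhiEq} gives the required property for them.
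\end{proof}

For a proper chart $a$ and any chart $f$ of $K$, define the random variable
\[\xi(a,f)=\omega^af(\omega^{af})^{-1}.\]
If $\varphi a=e\omega^a$ and $\varphi af=e'\omega^{af}$, then $\xi(a,f)=e^{-1}e'$. So $\xi(a,f)$ is a chart of $L$, and it lies in $H$ when $f\in G$. Its law does not depend on $a$. It is invariant under the stabilizer of $a$, and
\begin{equation}\label{XiCoc}
\xi(a,ff')=\xi(a,f)\,\xi(af,f').
\end{equation}

\subsection{Doubling}

\begin{lemma}\label{Double}
Given $N\ge1$ and $0<\varepsilon\le1/100$, there is an $N'$ with the following property. Let $\xi,\xi_0,\xi_1$ have the same law $p$ on a countable set, with $\xi_0$ and $\xi_1$ independent. Suppose there are sets $E(v)$ of at most $N$ pairs each such that $(\xi_0,\xi_1)\in E(\xi)$ with probability at least $1-\varepsilon$. Then some set of at most $N'$ values has $p$-measure at least $1-5\varepsilon$.
\end{lemma}

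\begin{proof}
Put $J=-\log p(\xi)$, $J_i=-\log p(\xi_i)$ and $d=\log(N/\varepsilon)$. For each $v$, the pairs in $E(v)$ of probability less than $e^{-d}p(v)$ have total probability at most $\varepsilon p(v)$. Summing over $v$ gives
\begin{equation}\label{Info}
\PP(J_0+J_1\le J+d)\ge1-2\varepsilon.
\end{equation}
Let $F(r)=\PP(J\le r)$, and let $r_0$ be the least $r$ with $F(r)\ge1/2$. Since $J_i\ge0$, \eqref{Info} gives $F(r+d)^2\ge F(r)-2\varepsilon$. For $r\ge r_0$ it follows that $1-F(r+d)\le\frac23(1-F(r)+2\varepsilon)$. Hence
\[1-F(r_0+ld)\le\tfrac12(\tfrac23)^l+4\varepsilon\qquad(l\ge0).\]
In particular $\PP(J>r_0+3d)<1/5$. On the other hand, \eqref{Info} gives
\[\PP(J\ge2r_0-d)\ge1/4-2\varepsilon>1/5.\]
So $r_0\le4d$. Choose $l$ with $\frac12(\frac23)^l\le\varepsilon$. The values of probability at least $e^{-(l+4)d}$ then have total probability at least $1-5\varepsilon$, and there are at most $e^{(l+4)d}$ of them.
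\end{proof}

Recall that $Q=V_1\times\dots\times V_m\le G$.

\begin{lemma}\label{Coll}
There is a $\delta>0$ such that, for every $\gamma\in Q$, two independent copies of $\xi(a,\gamma)$ agree with probability at least $\delta$.
\end{lemma}

\begin{proof}
Fix $j$, and let $p_0,p_1$ be the prefix maps that add a digit to one chosen coordinate other than the $j$-th. For $\gamma\in V_j$, formulas \eqref{Inter} and \eqref{XiCoc} give
\[\xi(a,\gamma)\,\xi(a\gamma,p_i)=\xi(a,p_i)\,\xi(ap_i,\gamma)\qquad(i=0,1).\]
Charts are injective. So the two variables $\xi(ap_i,\gamma)$ are determined by $\xi(a,\gamma)$ together with the four variables $\xi(a,p_i)$ and $\xi(a\gamma,p_i)$. The laws of these four do not depend on $\gamma$. So for $\varepsilon=1/(100m)$ there is a finite set of charts, independent of $\gamma$, that contains all four with probability at least $1-\varepsilon$.

The charts $ap_0$ and $ap_1$ are separated. By Lemma \ref{Ind}, the $\xi(ap_i,\gamma)$ are independent copies of $\xi(a,\gamma)$. Thus Lemma \ref{Double} applies, with one $N'$ for all $j$ and all $\gamma\in V_j$.

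An element $\gamma\in Q$ is a product of $m$ such elements. By \eqref{XiCoc}, some set of at most $(N')^m$ values contains $\xi(a,\gamma)$ with probability at least $1-5m\varepsilon\ge1/2$. By Cauchy--Schwarz we can take $\delta=\frac14(N')^{-m}$.
\end{proof}

\subsection{Rigidity of couplings}

\begin{lemma}\label{Into}
For almost every $x$ we have $\varphi_xG\varphi_x^{-1}\le H$.
\end{lemma}

\begin{proof}
Fix a proper chart $a$ with image $U$, and write $\omega=\omega^a$. For $\gamma\in G$ define $\hat\gamma\in G_U$ by $\hat\gamma a=a\gamma$. Then
\begin{equation}\label{OmEq}
\omega_{\hat\gamma\cdot x}=\omega_x^{a\gamma^{-1}}=c'(\gamma,x)\,\omega_x\gamma^{-1},
\end{equation}
where $c'(\gamma,\cdot)=\xi(a,\gamma^{-1})^{-1}$. This $c'$ is a cocycle into $H$. Let $Q$ act on $X\times X\times H$ by
\[\gamma(x,x',h)=\big(\hat\gamma\cdot x,\ \hat\gamma\cdot x',\ c'(\gamma,x')\,h\,c'(\gamma,x)^{-1}\big).\]

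By Lemma \ref{Coll}, the indicator of $X\times X\times\{1\}$ has inner product at least $\delta$ with each of its translates. So the vector of least norm in their closed convex hull is nonzero and invariant. Thus there is a $Q$-invariant set of finite positive measure. By \eqref{OmEq}, the map $(x,x',h)\mapsto\omega_{x'}^{-1}h\omega_x$ carries the action of $Q$ to conjugation on $\Homeo(K)$. By Lemma \ref{Conj}, its value on the invariant set is the identity. Hence $H\omega_x=H\omega_{x'}$ for a set of pairs of positive measure. By Fubini's theorem, some coset $H\omega_*$ contains $\omega_x$ with positive probability.

By \eqref{OmEq}, all the cosets $H\omega_*\gamma^{-1}$ with $\gamma\in G$ have this same probability. So there are finitely many of them, and hence only one. Thus $\omega_xG\omega_x^{-1}\le H$ when $\omega_x\in H\omega_*$. For such $x$, write $\varphi_xa=e\omega_x$ with $e$ a chart. Then $\varphi_x\hat\gamma\varphi_x^{-1}$ is $e(\omega_x\gamma\omega_x^{-1})e^{-1}$ on $e(L)$ and is the identity elsewhere, so it lies in $H$.

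For each proper set $W$, let $E_W$ be the event that $\varphi_xG_W\varphi_x^{-1}\le H$. Since $g\cdot E_W=E_{gW}$, these events all have the same probability, which we have shown to be positive. They grow as $W$ shrinks. As in Lemma \ref{Closed}, they therefore all agree almost surely. The common event is invariant, so it has probability $1$. The groups $G_W$ generate $G$.
\end{proof}

\begin{thm}\label{Coup}
Let $m,n\ge2$, and let $\Sigma$ be a coupling of $G=mV$ and $H=nV$. There is a measurable map $\varphi\colon\Sigma\to\Homeo(C^m,C^n)$ such that, almost everywhere,
\[\varphi_{gh\sigma}=h\varphi_\sigma g^{-1}\qquad\text{and}\qquad\varphi_\sigma G\varphi_\sigma^{-1}=H.\]
\end{thm}

\begin{proof}
Lemmas \ref{Graph} and \ref{Into} give $\varphi$ and one inclusion. By Lemma \ref{Graph}, exchanging $G$ and $H$ replaces $\varphi_\sigma$ by its inverse. This gives the other inclusion.
\end{proof}

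\section{Superrigidity}

In this section $G=nV$ with $n\ge2$, and $\mathcal N$ is the normalizer of $G$ in $\Homeo(C^n)$. The centralizer of $G$ is trivial by Lemma \ref{Conj}. So $\mathcal N$ embeds in $\operatorname{Aut}(G)$ and is countable. The arguments follow Furman \cite{Fu}.

\subsection{Measure equivalence}

\begin{lemma}\label{Rep}
Let $\Sigma$ be a coupling of $G$ with a countable group $\Lambda$. There are a homomorphism $\pi\colon\Lambda\to\mathcal N$ and a measurable map $\Phi\colon\Sigma\to\mathcal N$ such that $\Phi(g\lambda\sigma)=g\Phi(\sigma)\pi(\lambda)^{-1}$ and $E=\Phi^{-1}(1)$ has positive measure.
\end{lemma}

\begin{proof}
The quotient of $\Sigma\times\Sigma$ by the diagonal action of $\Lambda$ is a coupling of $G$ with itself. Theorem \ref{Coup} gives a $\Lambda$-invariant map $\varphi\colon\Sigma\times\Sigma\to\mathcal N$ with $\varphi(g\sigma,g'\sigma')=g\varphi(\sigma,\sigma')g'^{-1}$. The function
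\[\varphi(\sigma,\sigma')\,\varphi(\sigma',\sigma'')\,\varphi(\sigma,\sigma'')^{-1}\]
is defined on $(\Sigma\times\Sigma/G\times\Sigma/G)/\Lambda$, which has finite measure. It carries the action of $G$ on the first factor to conjugation. By Lemma \ref{Conj} it equals $1$.

Fix a typical $\sigma''$ and put $\Phi(\sigma)=\varphi(\sigma,\sigma'')$. Then $\Phi(g\sigma)=g\Phi(\sigma)$ and $\varphi(\sigma,\sigma')=\Phi(\sigma)\Phi(\sigma')^{-1}$. Invariance under $\Lambda$ says that $\Phi(\lambda\sigma)^{-1}\Phi(\sigma)$ does not depend on $\sigma$. Call it $\pi(\lambda)$. This defines a homomorphism. Finally, $\Phi$ takes some value $\alpha$ on a set of positive measure, and we replace $\Phi$ and $\pi$ by $\Phi\alpha^{-1}$ and $\alpha\pi\alpha^{-1}$.
\end{proof}

\begin{thm}\label{ME}
Let $n\ge2$. If a countable group $\Lambda$ is measure equivalent to $nV$, then it has a finite normal subgroup $F$ such that $\Lambda/F$ contains $nV$ as a normal subgroup of finite index. In particular, the groups $V,2V,3V,\dots$ are pairwise not measure equivalent.
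\end{thm}

\begin{proof}
Use Lemma \ref{Rep}. The translates of $E$ by $G$ are disjoint, so $E$ has finite measure. The kernel $F$ of $\pi$ preserves $E$, so it is finite. For $g\in G$, the sets $\Lambda gE=\Phi^{-1}(g\pi(\Lambda))$ all have the same positive measure in $\Sigma/\Lambda$. So $G\cap\pi(\Lambda)$ has finite index in $G$, and hence $G\le\pi(\Lambda)$. In the same way, the sets $G\lambda E$ in $\Sigma/G$ show that $G$ has finite index in $\pi(\Lambda)$.

If $\Lambda=mV$, then simplicity gives $mV\cong nV$, and so $m=n$ by \cite{BL}.
\end{proof}

\subsection{Orbit equivalence}

Two actions on probability spaces are \emph{orbit equivalent} if an isomorphism of the spaces carries orbits onto orbits. They are \emph{conjugate} if an isomorphism of the spaces is equivariant for an isomorphism of the groups.

\begin{thm}\label{OE}
Let $n\ge2$. If a free, ergodic, probability measure preserving action of $nV$ is orbit equivalent to a free action of a countable group $\Lambda$, then $\Lambda\cong nV$ and the two actions are conjugate.
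\end{thm}

\begin{proof}
Let both groups act on one space with the same orbits, and let $\Sigma$ be the orbit relation with its usual measure. Let $G$ act on the first coordinate and $\Lambda$ on the second. This is an ergodic coupling, and the diagonal is a fundamental domain for both groups. The actions of $G$ on $\Sigma/\Lambda$ and of $\Lambda$ on $\Sigma/G$ are the given ones.

Take $\Phi$, $\pi$ and $E$ from Lemma \ref{Rep}. Since $G\le\pi(\Lambda)$, ergodicity shows that $\Phi$ takes its values in $\pi(\Lambda)$. All its fibers have the measure of $E$. So
\[[\pi(\Lambda):G]\vol(E)=\vol(\Sigma/G)=\vol(\Sigma/\Lambda)=\vol(E)/|\ker\pi|.\]
Thus $\pi$ is an isomorphism onto $G$. Now $E$ is a fundamental domain for both groups, and it is invariant under the pairs $(\pi(\lambda),\lambda)$. The resulting bijections $\Sigma/\Lambda\cong E\cong\Sigma/G$ give the conjugacy.
\end{proof}

\subsection{Lattices}

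\begin{thm}\label{Lat}
Let $n\ge2$, and let $nV$ be a lattice in a second countable, locally compact group $\mathcal G$. Then $\mathcal G$ has a compact, open, normal subgroup such that $nV$ embeds with finite index in the quotient.
\end{thm}

\begin{proof}
Left and right translation make $\mathcal G$ a coupling of $G$ with itself. Theorem \ref{Coup} gives $\varphi\colon\mathcal G\to\mathcal N$ with $\varphi(gsg')=g\varphi(s)g'$. The function $\varphi(s)\varphi(s^{-1}t)\varphi(t)^{-1}$ is defined on $\mathcal G/G\times\mathcal G/G$, and carries the diagonal action of $G$ to conjugation. By Lemma \ref{Conj} it equals $1$.

So $\varphi$ is multiplicative almost everywhere. It therefore agrees almost everywhere with a continuous homomorphism to the discrete group $\mathcal N$ \cite[Appendix B]{Zi}. This homomorphism is the identity on $G$. Its kernel is open and has disjoint translates under $G$, so it has finite Haar measure and is compact. The image of $G$ is a lattice in the discrete quotient, and so has finite index.
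\end{proof}

\section{The group $V$}

Theorem \ref{Coup} fails for $m=n=1$. With only one direction in which to cut, the two halves of every chart can be exchanged at random.

Let $I$ be the set of charts of $C$. Let $p_0,p_1$ be the prefix maps onto the two halves of $C$, and let $\tau\in V$ exchange them. Let $X$ be the space of functions $x\colon I\to\mathbf Z/2$ with $x(e\tau)=x(e)$, with the uniform product measure. The group $V$ acts by $(gx)(ge)=x(e)$. Given $x$, define the twisted halves of a chart by $e*i=ep_{i+x(e)}$, and iterate to define $e*w$ for a word $w$. Two charts with disjoint images are, in order, the twisted halves of exactly one chart. Indeed there are two candidates, $e$ and $e\tau$, and they have the same value of $x$.

For $g\in V$, let $\varphi_{x,g}$ be the homeomorphism that carries each box $B_w$ to the image of $g*w$. For long $w$ the chart $g*w$ is a prefix map, and every prefix map has the form $1*u$. So $\varphi_{x,g}=\varphi_{x,1}h$, where $h\in V$ satisfies $hp_w=p_u$ whenever $g*w=1*u$. Conversely, given $h$, merging twisted halves produces exactly one such $g$. Thus $g\mapsto\varphi_{x,g}$ is a bijection from $V$ to $\varphi_{x,1}V$. Also $h\varphi_{x,g}=\varphi_{hx,hg}$ for $h\in V$.

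It follows that $V\times V$ acts on $\Sigma=\{(x,\varphi_{x,g})\}\cong X\times V$ by
\[(h,h')(x,\varphi)=(hx,h\varphi h'^{-1}).\]
The set where $g=1$ is a fundamental domain for both factors, so $\Sigma$ is a coupling. The map $(x,\varphi)\mapsto\varphi$ is equivariant. It is the only equivariant map to $\Homeo(C)$, since for any other such map $\varphi'$, Lemma \ref{Conj} applies to $\varphi^{-1}\varphi'$. But $\varphi_{x,1}$ is a Haar random automorphism of the binary tree, and the normalizer of $V$ is countable. So $\varphi$ almost never normalizes $V$.

We do not know whether, for $n\ge2$, the group $nV$ is determined by its von Neumann algebra, or whether every group quasi-isometric to $nV$ satisfies the conclusion of Theorem \ref{ME}. Section \ref{CocSec} conditions random walks on subsets of an invariant probability space, and neither question supplies such a space.

\begin{thebibliography}{99}

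\bibitem{BFS} U. Bader, A. Furman and R. Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. \textbf{194} (2013), 313--379.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{BL} C. Bleak and D. Lanoue, \emph{A family of non-isomorphism results}, Geom. Dedicata \textbf{146} (2010), 21--26.

\bibitem{B1} M. G. Brin, \emph{Higher dimensional Thompson groups}, Geom. Dedicata \textbf{108} (2004), 163--192.

\bibitem{B2} M. G. Brin, \emph{Presentations of higher dimensional Thompson groups}, J. Algebra \textbf{284} (2005), 520--558.

\bibitem{B3} M. G. Brin, \emph{On the baker's map and the simplicity of the higher dimensional Thompson groups $nV$}, Publ. Mat. \textbf{54} (2010), 433--439.

\bibitem{FMWZ} M. G. Fluch, M. Marschler, S. Witzel and M. C. B. Zaremsky, \emph{The Brin--Thompson groups $sV$ are of type $F_\infty$}, Pacific J. Math. \textbf{266} (2013), 283--295.

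\bibitem{Fu} A. Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. (2) \textbf{150} (1999), 1059--1081.

\bibitem{Ga} D. Gale, \emph{The game of Hex and the Brouwer fixed-point theorem}, Amer. Math. Monthly \textbf{86} (1979), 818--827.

\bibitem{GH} V. Guirardel and C. Horbez, \emph{Measure equivalence rigidity of $\mathrm{Out}(F_N)$}, arXiv:2103.03696.

\bibitem{HM} J. Hennig and F. Matucci, \emph{Presentations for the higher-dimensional Thompson groups $nV$}, Pacific J. Math. \textbf{257} (2012), 53--74.

\bibitem{HH} C. Horbez and J. Huang, \emph{Measure equivalence rigidity among the Higman groups}, arXiv:2206.00884.

\bibitem{Ki} Y. Kida, \emph{Measure equivalence rigidity of the mapping class group}, Ann. of Math. (2) \textbf{171} (2010), 1851--1901.

\bibitem{MB} N. Matte Bon, \emph{Rigidity properties of full groups of pseudogroups over the Cantor set}, arXiv:1801.10133.

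\bibitem{SS} R. Sauer and E. Schesler, \emph{Higher Brin--Thompson groups are Kazhdan}, with an appendix by F. Fournier-Facio, arXiv:2610.09524.

\bibitem{Sh} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000), 1--54.

\bibitem{Zi} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
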